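\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\kk}{\mathbf k}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbf L}
\newcommand{\pp}{\mathbf p}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\sub}[1]{\medskip\noindent\textbf{#1.}\ }
\newcommand{\stat}[2]{\medskip\noindent\textbf{#1.}\ {\itshape #2}\medskip}
\title{Characters of parabolic subgroups and character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

Let $G$ be a reductive algebraic group, which we allow to be disconnected, and let $\pi$ be the fundamental group of a closed orientable surface of genus $g\ge1$. We study the character variety $X_G=\Hom(\pi,G)/\!/G^0$, whose points are the closed $G^0$-orbits of homomorphisms $\pi\to G$.

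Suppose that $G$ is defined over $\Fq$, with Frobenius map $F$. As a step towards the character theory of $G^F$, Lusztig [L] gave a geometric basis for the $G^{0F}$-invariant functions on $G^F$. One of the chief uses of characters is to count solutions of equations. For a finite group $H$ and $s\in\mathbf C$ put
\[
\zeta_H=\sum_{\psi\in\operatorname{Irr}H}(|H|/\psi(1))^s,\qquad N(H)=|H|\,\zeta_H .
\]
The formula of Frobenius and Mednykh says that $|\Hom(\pi,H)|=N(H)$ for $s=2g-2$. When all solutions are irreducible, as for the smooth twisted varieties of [HR], such a formula counts the points of the quotient. To count the points of the singular variety $X_G$ one has to discard the orbits which are not closed. These come from parabolic subgroups, whose characters are not known.

We show that these unknown characters cancel, and that what is left is governed by nilpotent orbits. Let $\PP(G)$ be the alternating sum of the numbers $N(P^F)$ over the $F$-stable parabolic subgroups $P$. Let $\LL(G)$ be the part of this sum which comes from characters of the Levi quotients (see 3.1). Theorem 3.2 states that, in large characteristic,
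\[
\LL(G)=\sum_{(e,h)}q^{\,s\dim(G^0e)/2}\,\PP(Z_{e,h}).
\]
Here $e$ runs over the rational nilpotent elements, $2h$ over the rational cocharacters associated with $e$, and $Z_{e,h}$ is the centralizer of the pair.

From this we deduce our main results. Theorem 4.5, together with 3.7, is a formula for $|X_G^F|$, for every $G$ and every genus, in terms of the character degrees of reductive subgroups of $G$. Theorem 6.3 states that for every complex reductive group $G$ the variety $X_G$ and its irreducible locus have polynomial count. Hence the formula gives their $E$-polynomials. Disconnected groups enter even for connected $G$, since $Z_{e,h}$ is in general disconnected. No result of [L] is needed in the proofs.

For $g\ge2$ the $E$-polynomial of $X_G$ was found for $SL_2$ in [MM] and for $GL_n,SL_n$ with $n\le3$ in [BH]. We know of no earlier formula for the groups $Sp_4$ or $G_2$. The quotient stack, for connected $G$ with connected centre, is counted in [BK]. The cohomology of the stack is related to the intersection cohomology of $X_G$ in [DHS] (for $GL_n$) and in [BDIKP]. For free groups and for the partition of $X_G$ by Levi subgroups see [MR], [FGZ].

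Alternating sums like $\PP(G)$ come from the conjectures of Alperin and Dade [KR], and Olsson and Uno [OU] evaluated such sums for $GL_n$. In \S3 we use the depth of a character, in the manner of Moy and Prasad [MP], together with Kempf's optimal cocharacters [Ke] and Kawanaka's Heisenberg representations [Ka]. The contraction in 1.4 is that of [CLT], [Se], and the stratification in \S5 follows Mellit [Me].

The formula is proved only in characteristic greater than $3\dim G$. It gives the $E$-polynomial of $X_G$, not the individual Betti numbers.

\medskip
\emph{Notation.} Except in 6.3, the ground field $\kk$ is an algebraic closure of $\Fq$, of characteristic $p$, and $F$ is a Frobenius map of $G$ over $\Fq$. We write $\cZ_H$ for the centre of $H$ and $Z_H(\cdot)$ for a centralizer. The Lie algebra of the derived group of $G^0$ is $\fg$. By a \emph{Levi subgroup} of $G$ we mean the centralizer in $G$ of a torus. For a connected reductive group $H$ over $\Fq$ of $\Fq$-rank $r$ we put $\varepsilon(H)=(-1)^r$.

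\section*{Contents}
\noindent
1. The building.\\
2. Nilpotent elements.\\
3. Characters of parabolic subgroups.\\
4. Closed orbits.\\
5. The variety of homomorphisms.\\
6. Polynomial count.\\
7. Examples.

\section*{1. The building}

\sub{1.1} In this section we give two rules (1.4, 1.6) for computing Euler integrals on the building of $G$.

\sub{1.2} For a torus $S$ put $Y_S=\Hom(\kk^*,S)\otimes\mathbf R$. A \emph{real cocharacter} of $G$ is an element $x\in Y_S$ for some torus $S\subset G$. There is a smallest such torus $S_x$, and a character of $S_x$ is determined by its value on $x$. We call $x$ \emph{split} if $S_x$ is $F$-stable and split over $\Fq$.

A real cocharacter $x$ defines a grading $\fg=\bigoplus_{r\in\mathbf R}\fg_{x,r}$. The root subgroups on which $x$ is $>0$, $\ge r$, $>r$ (for $r>0$) generate connected unipotent groups $U_x$, $U_{x,\ge r}$, $U_{x,>r}$. We put $L_x=Z_G(S_x)$ and $P_x=L_xU_x$. There is an ordinary cocharacter $\lambda$ of $S_x$ with $L_\lambda=L_x$, $U_\lambda=U_x$. Then $P_x$ is the set of $a\in G$ for which $\lim_{t\to0}\lambda(t)a\lambda(t)^{-1}$ exists, and the limit is the projection of $a$ to $L_x$. Since $\lambda$ contracts $U_x$ to $1$,

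(a) \emph{a closed subgroup of $U_x$ normalized by $S_x$ is connected.}

For real cocharacters $x,x'$ in a common maximal torus we put
\[
(x,x')=\sum_\alpha\alpha(x)\alpha(x')+(x,x')_0 .
\]
Here $\alpha$ runs over the roots, and $(\,,)_0$ comes from a fixed $G$-invariant positive definite form on $Y_{G^0/[G^0,G^0]}$. The form $(\,,)$ is positive definite and invariant under conjugation by $G$.

\sub{1.3} Let $\cV=\cV_G$ be the set of split real cocharacters modulo the relation $x\sim{}^ux$, $u\in U_x^F$. This is the vector building of $G^0$ over $\Fq$, the cone over the spherical building of [CLT]. We recall its standard properties.

The spaces $Y_S$, for $S$ a maximal split torus, embed in $\cV$ and are called apartments. Any two points lie in an apartment. The segment joining them there does not depend on the apartment and depends continuously on its ends. The building is a finite disjoint union of relatively open polyhedral cones, the facets, one for each $F$-stable parabolic subgroup of $G^0$. The point defined by $x$ has $|U_x^F|$ representatives, and its stabilizer in $G^F$ is $P_x^F$. If $H\subset G$ is a closed $F$-stable reductive subgroup, the natural map $\cV_H\to\cV_G$ is injective, since it is so on each apartment.

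A function on $\cV$ is \emph{polyhedral} if it is a finite linear combination of characteristic functions of relatively open convex polyhedra $\sigma$, each contained in a facet. Its Euler integral is defined by linearity and $\int_\sigma1=(-1)^{\dim\sigma}$. More generally, the Euler integral is defined for semialgebraic sets. It gives the usual Euler characteristic of a compact set, and it satisfies Fubini's theorem [vdD]. The fixed point set of any element of $G^F$ is a polyhedral cone.

Two points of $\cV$ are \emph{opposite} if they are of the form $v,-v$ in some apartment.

\stat{Lemma 1.4}{Let $C\subset\cV$ be a closed convex polyhedral cone. Assume that $C$ contains a point $v_0$ and contains no point opposite to $v_0$. Then $\int_C1=0$.}

We have $v_0\ne0$. For $x\in C-\{0\}$ the segment from $x$ to $v_0$ lies in $C-\{0\}$. Hence $C-\{0\}$ is contractible, and so is the compact set $\Sigma$ of unit vectors in $C$. As $C=\{0\}\sqcup(\Sigma\times\mathbf R_{>0})$, we get $\int_C1=1-\chi(\Sigma)=0$.

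\sub{1.5} Let $y$ be a split real cocharacter and $L=L_y$. Since $S_y$ is central in $L$, both $y+v$ and $(v,y)$ make sense for $v\in\cV_L$. The map $v\mapsto y+v$ identifies a neighbourhood of $0$ in $\cV_L$ with a neighbourhood of $y$ in $\cV$. If $v\in\cV_L$ and $\epsilon>0$ is small, then
\[
P_{y+\epsilon v}^F=(P_v\cap L)^FU_y^F,\qquad
\fg_{y+\epsilon v,>1}=\fg_{y,>1}\oplus(\fg_{y,1}\cap\fg_{v,>0}).\tag{a}
\]
For a polyhedral function $f$ on $\cV$ we define $f_y$ on $\cV_L$ by $f_y(v)=f(y+\epsilon v)$, $\epsilon>0$ small. We put
\[
m_y(f)=\int_{\{v\in\cV_L;\,(v,y)\ge0\}}f_y .
\]
This depends only on the point of $\cV$ defined by $y$.

\stat{Lemma 1.6}{We have $m_y(f)=0$ for all but finitely many $y\in\cV$, and $\int_{\cV}f=\sum_{y\in\cV}m_y(f)$.}

We may assume that $f$ is the characteristic function of a polyhedron $\sigma$ as in 1.3. If $y\notin\bar\sigma$ then $f_y=0$. If $y\in\bar\sigma$ then $f_y$ is the characteristic function of the relatively open convex cone $\sigma_y=\mathbf R_{>0}(\sigma-y)$.

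Suppose that $(\cdot,y)$ takes a negative value on $\sigma_y$. Then the part of $\sigma_y$ where $(\cdot,y)\ge0$ is either empty or the union of two relatively open convex sets of consecutive dimensions. So $m_y(f)=0$. The remaining case is that $(x-y,y)\ge0$ for all $x\in\sigma$. This holds for exactly one $y$, namely the point of $\bar\sigma$ nearest to $0$. For this $y$ we have $m_y(f)=(-1)^{\dim\sigma}$. The lemma follows.

\section*{2. Nilpotent elements}

\sub{2.1} \emph{In this section and the next we assume that $p>3\dim G$.} This condition passes to closed subgroups. It implies that the Killing form $\kappa$ of $\fg$ is nondegenerate.

A \emph{Dynkin pair} is a pair $(e,h)$ where $e\in\fg$ is nilpotent and $2h$ is a cocharacter associated with $e$ in the sense of [J, \S5]. Such a cocharacter has values in the derived group of $G^0$, and $h=0$ if and only if $e=0$. Let $\cN_G$ be the set of Dynkin pairs and let $\cN_G^F$ be the set of those with $e\in\fg^F$ and $h$ split. We put $Z_{e,h}=Z_G(e)\cap L_h$ and $d(e)=\frac12\dim(G^0e)$. We use the following known facts; see [C, Ch.~5], [J, \S5], [Mc].

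(a) \emph{For $(e,h)\in\cN_G$ we have $e\in\fg_{h,1}$, and $\ad(e)^{2r}:\fg_{h,-r}\to\fg_{h,r}$ is bijective for all $r\in\frac12\mathbf N$. We have $d(e)=\dim U_h-\frac12\dim\fg_{h,1/2}$.}

(b) \emph{For $e$ nilpotent, each maximal torus of the stabilizer of $\kk e$ in $G^0$ contains the image of exactly one cocharacter associated with $e$.}

(c) \emph{The groups $Z_{e,h}$ are reductive, and $G^0$ has finitely many orbits on $\cN_G$.}

\sub{2.2} Let $(e,h)\in\cN_G$ and let $v$ be a real cocharacter of $L_h$ such that $e\in\fg_{v,\ge0}$. Let $e_0$ be the component of $e$ in $\fg_{v,0}$. We show:

(a) \emph{$(v,h)\ge0$. If $(v,h)=0$ then $\ad(e_0):\fg_{h,0}\to\fg_{h,1}$ is surjective.}

\noindent
Let $t_r$ be the sum of the weights of $v$ on $\fg_{h,r}$. Then $(v,h)=\sum_{r>0}r(t_r-t_{-r})$. The bijection $\ad(e)^{2r}$ of 2.1(a) does not lower $v$-weights. Expand its determinant in bases of $v$-weight vectors. Any nonzero term shows that $t_r\ge t_{-r}$. If $t_r=t_{-r}$, every nonzero term involves only matrix entries which preserve the weight, so the determinant is also that of $\ad(e_0)^{2r}$. Thus $(v,h)\ge0$, and in the case of equality $\ad(e_0)^2:\fg_{h,-1}\to\fg_{h,1}$ is bijective. This proves (a).

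Applying (a) to $v$ and $-v$ we obtain:

(b) \emph{if $e\in\fg_{v,0}$ then $(v,h)=0$.}

\stat{Proposition 2.3}{Let $y$ be a split real cocharacter, $L=L_y$, $e\in\fg_{y,-1}^F$, $Z=Z_L(e)$, and
\[
C_e=\{v\in\cV_L;\ e\in\fg_{v,\ge0},\ (v,y)\ge0\}.
\]

{\rm(a)} If $(e,-y)\notin\cN_G$, then the fixed point set $C_e^K$ of any subgroup $K$ of $Z^F$ has Euler integral $0$.

{\rm(b)} If $(e,-y)\in\cN_G$, then $C_e=\cV_Z$.}

The set $C_e$ meets each apartment of $\cV_L$ in an intersection of finitely many closed half-spaces through $0$. Hence $C_e$ and $C_e^K$ are closed convex polyhedral cones.

We prove (a). The element $e$ is nilpotent, and $S_y$ stabilizes $\kk e$. Choose an $F$-stable maximal torus of the stabilizer of $\kk e$ which contains $S_y$. By 2.1(b) it gives a Dynkin pair $(e,h)$, and $h$ is split by the uniqueness in 2.1(b). Put $v=y+h$. Then $v\ne0$ and $e\in\fg_{v,0}$. By 2.2(b) we have $(v,y)=(v,v)>0$.

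Hence $(\cdot,y)$ has a positive maximum on the unit vectors of $C_e$. It is attained at only one point $v_0$, for the normalized sum of two such points would give a larger value. So $v_0$ is fixed by $Z^F$. On a point of $\cV_L$ opposite to $v_0$ the function $(\cdot,y)$ is negative. Now (a) follows from Lemma 1.4, applied in $\cV_L$.

We prove (b). Put $h=-y$. By 2.2(b) we have $\cV_Z\subset C_e$. Conversely, let $v$ be a split real cocharacter of $L$ representing a point of $C_e$. Then $(v,h)\le0$. By 2.2(a), the map $\ad(e_0):\fg_{h,0}\to\fg_{h,1}$ is surjective. It preserves $v$-weights. Hence the orbit of $e_0$ under $U'=U_v\cap L$ is open in the affine space $e_0+(\fg_{h,1}\cap\fg_{v,>0})$. Being an orbit of a unipotent group, it is also closed. So it is the whole affine space and contains $e$.

By 1.2(a) the stabilizer of $e_0$ in $U'$ is connected. By Lang's theorem $e={}^ue_0$ for some $u\in U'^F$. Then ${}^uv$ is a split real cocharacter of $Z$ which represents the same point as $v$. The proposition is proved.

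\section*{3. Characters of parabolic subgroups}

\sub{3.1} We fix $s\in\mathbf C$ and define
\[
\PP(G)=\int_{x\in\cV}N(P_x^F),\qquad
\LL(G)=\int_{x\in\cV}|U_x^F|^{s+1}N(L_x^F).
\]
The second integrand is the contribution to $N(P_x^F)$ of the characters which are trivial on $U_x^F$. If $G$ is connected, both integrands are constant on facets. In that case
\[
\PP(G)=|G^F|\sum_J\varepsilon(\cZ_{L_J}^0)\,\zeta_{P_J^F},\qquad
\LL(G)=|G^F|\sum_J\varepsilon(\cZ_{L_J}^0)\,|U_J^F|^s\zeta_{L_J^F},
\]
where $P_J=L_JU_J$ runs over the $F$-stable parabolic subgroups containing a given $F$-stable Borel subgroup.

\stat{Theorem 3.2}{If $p>3\dim G$ then
\[
\LL(G)=\sum_{(e,h)\in\cN_G^F}q^{sd(e)}\,\PP(Z_{e,h}).
\]}

The proof occupies 3.3--3.6. For $x\in\cV$ let $f(x)$ be the contribution to $N(P_x^F)$ of the characters which are trivial on the normal subgroup $U_{x,>1}^F$. The function $f$ is polyhedral. We compute its integral in two ways.

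\sub{3.3} We show:

(a) $\int_{\cV}f=\LL(G)$.

\noindent
Let $x$ be a unit vector and let $\psi$ be an irreducible character of $P_x^F$ which is not trivial on $U_x^F$. Let $r>0$ be maximal such that $\psi$ is not trivial on $U_{x,\ge r}^F$. For $t>0$ we have $P_{tx}=P_x$ and $U_{tx,>1}=U_{x,>1/t}$. So $\psi$ contributes to $f(tx)$ exactly for $t$ in $(0,1/r]$, an interval with Euler integral $0$. Thus the function $f(x)-|U_x^F|^{s+1}N(L_x^F)$, which vanishes at $0$, has integral $0$ on each open ray. Now (a) follows from Fubini's theorem.

\sub{3.4} Let $y\ne0$ be a split real cocharacter and $L=L_y$. For $r>0$ the root subgroups identify $U_{y,\ge r}/U_{y,>r}$ with $\fg_{y,r}$, and commutators correspond to brackets. The action of $L$ on this quotient is linear, because it commutes with $S_y$, which acts through a single nontrivial character. So the identification is $L$-equivariant.

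Fix a nontrivial character $\vartheta$ of the additive group $\Fq$. For $e\in\fg_{y,-1}^F$ let $\xi_e$ be the character $\vartheta(\kappa(e,\cdot))$ of $\fg_{y,1}^F$, viewed as a character of $U_{y,\ge1}^F$. It is fixed by $U_y^F$. For a subgroup $K$ of $Z_L(e)^F$ let $\phi_e(K)$ be the contribution to $N(KU_y^F)$ of the characters lying over $\xi_e$.

Let $v\in\cV_L$. By 1.5(a), an irreducible character of $P_{y+\epsilon v}^F$ is trivial on $U_{y+\epsilon v,>1}^F$ if and only if it lies over some $\xi_e$ with $e\in\fg_{v,\ge0}$. The stabilizer of $\xi_e$ in $P_{y+\epsilon v}^F$ is $K_{e,v}U_y^F$, where $K_{e,v}$ is the stabilizer of $v$ in $Z_L(e)^F$. The Clifford correspondence preserves the quotient of the group order by the degree. The index of the stabilizer is the size of the orbit of $\xi_e$. Therefore $f_y(v)=\sum_e\phi_e(K_{e,v})$, summed over all $e\in\fg_{y,-1}^F\cap\fg_{v,\ge0}$. It follows that
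\[
m_y(f)=\sum_{e\in\fg_{y,-1}^F}\ \int_{v\in C_e}\phi_e(K_{e,v}).\tag{a}
\]
We show:

(b) \emph{if $(e,-y)\notin\cN_G$, then the term of $e$ in {\rm(a)} is $0$.}

\noindent
By M\"obius inversion on the set of subgroups of $Z_L(e)^F$, there are numbers $b(K)$ such that $\phi_e(K')=\sum_{K\subset K'}b(K)$ for all $K'$. The term of $e$ is then $\sum_Kb(K)\int_{C_e^K}1$. This is $0$ by 2.3(a).

\sub{3.5} In the setup of 3.4 assume that $(e,h)\in\cN_G$, where $h=-y$. Put $Z=Z_{e,h}$. We show that for every subgroup $K$ of $Z^F$,
\[
\phi_e(K)=|U_y^F|\,q^{sd(e)}N(K).\tag{a}
\]
The weights of $y$ on $\fg$ lie in $\frac12\mathbf Z$, and $e\ne0$. Hence $\mathcal H=U_y^F/\ker\xi_e$ is a central extension of $V=\fg_{y,1/2}^F$ by a group of order $p$. Its commutator pairing is $\vartheta(\kappa([e,a],b))$, which is nondegenerate by 2.1(a). So $U_y^F$ has a unique irreducible character $\eta$ over $\xi_e$, and $\eta(1)=|V|^{1/2}$.

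The element $(2h)(-1)$ commutes with $Z$. It acts trivially on the centre of $\mathcal H$ and by $-1$ on $V$. As $p$ is odd, the elements of $\mathcal H$ which it inverts form a $Z^F$-stable section of $\mathcal H\to V$. This identifies $\mathcal H$ with the standard Heisenberg group of the symplectic $\mathbf F_p$-space $V$, with $Z^F$ acting through $Sp(V)$. The Weil representation [G] therefore extends $\eta$ to a character $\tilde\eta$ of $Z^FU_y^F$.

It follows that the irreducible characters of $KU_y^F$ over $\xi_e$ are the distinct characters $\tilde\eta\psi$, $\psi\in\operatorname{Irr}K$. Since $|U_y^F|/\eta(1)=q^{d(e)}$ by 2.1(a), we obtain (a).

\sub{3.6} By 3.4, 3.5 and 2.3(b), for $y\ne0$ we have
\[
m_y(f)=|U_y^F|\sum_{e;\ (e,-y)\in\cN_G^F}q^{sd(e)}\PP(Z_{e,-y}).
\]
The point $y$ has $|U_y^F|$ representatives, all conjugate under $G^F$. Hence $\sum_{y\ne0}m_y(f)$ is the sum of the terms with $e\ne0$ in Theorem 3.2. For $x$ near $0$ we have $U_{x,>1}=\{1\}$. So $m_0(f)=\PP(G)$, which is the term with $e=0$. Lemma 1.6 and 3.3(a) now give the theorem.

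\sub{3.7} If $e\ne0$ then $\dim Z_{e,h}<\dim G$. So Theorem 3.2 can be solved for $\PP(G)$:
\[
\PP(G)=\sum_{r\ge0}(-1)^r\sum q^{s(d(e_1)+\dots+d(e_r))}\,\LL(Z_r).\tag{a}
\]
The inner sum is over all sequences $(e_i,h_i)\in\cN^F_{Z_{i-1}}$, $1\le i\le r$, with $e_i\ne0$. Here $Z_0=G$, the group $Z_i$ is the centralizer of $(e_i,h_i)$ in $Z_{i-1}$, and $d(e_i)$ is computed in $Z_{i-1}$. The right hand side of (a) involves characters of reductive groups only.

\section*{4. Closed orbits}

\sub{4.1} \emph{From now on $s=2g-2$.} In this section $p$ is arbitrary. We say that $\rho\in\Hom(\pi,G)$ is \emph{closed} if its $G^0$-orbit is closed. The following facts are due to Richardson and to Bate, Martin and R\"ohrle; see [BMR, \S3] and, for disconnected groups, [BMR, \S6].

(a) \emph{If $\rho$ is closed then $Z_G(\rho)$ is reductive. If moreover $\rho(\pi)\subset P_x$, then $\rho(\pi)\subset{}^uL_x$ for some $u\in U_x$.}

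(b) \emph{If $\rho(\pi)$ lies in a Levi subgroup $L$, then $\rho$ is closed for $L$ if and only if it is closed for $G$.}

We say that $\rho$ is \emph{irreducible in $L$} if it is a closed element of $\Hom(\pi,L)$ and $Z_L(\rho)^0=\cZ_L^0$. Let $I(L)$ be the number of homomorphisms $\pi\to L^F$ which are irreducible in $L$. Let $X_G^{irr}$ be the open subset of $X_G$ formed by the orbits which are irreducible in $G$.

Let $\rho$ be closed and $C=Z_G(\rho)^0$. We show:

(c) \emph{the maps $T\mapsto Z_G(T)$, $L\mapsto\cZ_L^0$ are inverse bijections between the maximal tori of $C$ and the Levi subgroups in which $\rho$ is irreducible.}

\noindent
Let $T$ be a maximal torus of $C$ and $L=Z_G(T)$. Then $T\subset\cZ_L^0\subset Z_L(\rho)^0=Z_C(T)=T$. By (b), $\rho$ is irreducible in $L$. Conversely, let $\rho$ be irreducible in $L$ and $T=\cZ_L^0$. Then $L=Z_G(T)$ and $Z_C(T)=T$, so $T$ is a maximal torus of $C$.

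\sub{4.2} Let $C$ be a connected reductive group over $\Fq$ and let $T$ run over its $F$-stable maximal tori. Then
\[
\int_{\cV_C}1=\varepsilon(C)|C^F|_p=\sum_T\varepsilon(T),\qquad \sum_T|T^F|=|C^F|.\tag{a}
\]
The first equality is the formula for the degree of the Steinberg character. For the others, recall that a sum of an invariant function $u(T)$ equals $|C^F||W|^{-1}\sum_{w\in W}u(T_w)/|T_w^F|$, where $W$ is the Weyl group. This gives the last equality. It reduces the second to the identity $1=|W|^{-1}\sum_wR_{T_w}(1)$ for Deligne--Lusztig characters, evaluated at the unit element. See [C, Ch.~3, 6, 7].

\stat{Lemma 4.3}{Let $\rho\in\Hom(\pi,G^F)$ and let $\cV^\rho$ be the fixed point set of $\rho(\pi)$ in $\cV$. If $\rho$ is not closed then $\int_{\cV^\rho}1=0$. If $\rho$ is closed then $\cV^\rho=\cV_C$, where $C=Z_G(\rho)^0$.}

The set $\cV^\rho$ is a closed convex polyhedral cone. Assume that $\rho$ is not closed. By the rational form of the Hilbert--Mumford criterion [Ke, \S4], there is a cocharacter $\lambda$ defined over $\Fq$ such that $\lim_{t\to0}{}^{\lambda(t)}\rho$ exists and is not in the orbit of $\rho$. Then $\lambda\in\cV^\rho$. A point opposite to $\lambda$ has the form $-{}^u\lambda$ with $u\in U_\lambda^F$. If it were in $\cV^\rho$, we would have $\rho(\pi)\subset{}^uL_\lambda$. The limit would then be ${}^{u^{-1}}\rho$, which is in the orbit. So Lemma 1.4 applies.

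Assume that $\rho$ is closed. Clearly $\cV_C\subset\cV^\rho$. Let $x$ represent a point of $\cV^\rho$. By 4.1(a) the $F$-stable set $\{u\in U_x;\ \rho(\pi)\subset{}^uL_x\}$ is not empty. For $u$ in this set, ${}^{u^{-1}}\rho$ is the projection of $\rho$ to $L_x$. Hence the set is a coset of $Z_{U_x}(\rho)$. This group is connected, by 1.2(a) applied to ${}^ux$. By Lang's theorem we can take $u\in U_x^F$. Then ${}^ux$ is a split real cocharacter of $C$. The lemma is proved.

\sub{4.4} Below, $L$ and $M$ run over the finite set of $F$-stable Levi subgroups of $G$. We define integers $c(L)$ by descending induction, through the equations
\[
\sum_{M\supset L}c(M)=\varepsilon(\cZ_L^0)\,|\cZ_L^{0F}| .
\]

\stat{Theorem 4.5}{We have
\begin{align}
\PP(G)&=\sum_L\varepsilon(\cZ_L^0)\,I(L),\tag{a}\\
|(X_G^{irr})^F|&=|G^{0F}|^{-1}|\cZ_G^{0F}|\,I(G),\tag{b}\\
|X_G^F|&=|G^{0F}|^{-1}\sum_L|\cZ_L^{0F}|\,I(L)=|G^{0F}|^{-1}\sum_Lc(L)\,\PP(L).\tag{c}
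\end{align}
If $p>3\dim G$, the numbers $\PP(L)$ are given by {\rm3.7(a)}.}

Since $N(P_x^F)=|\Hom(\pi,P_x^F)|$, we have $\PP(G)=\sum_\rho\int_{\cV^\rho}1$, where $\rho$ runs over $\Hom(\pi,G^F)$. Now (a) follows from 4.3, 4.2(a) and 4.1(b),(c).

For an $F$-stable $G^0$-orbit $O$, Lang's theorem gives $\sum_{\rho\in O^F}|Z_G(\rho)^{0F}|=|G^{0F}|$. Summing over the irreducible orbits we get (b). Summing over the closed orbits and using 4.2(a), 4.1(c) we get the first equality in (c).

The Levi subgroups of $M$ are the Levi subgroups of $G$ contained in $M$. So (a), applied to each $M$, gives
\[
\sum_Mc(M)\PP(M)=\sum_L\varepsilon(\cZ_L^0)I(L)\sum_{M\supset L}c(M)=\sum_L|\cZ_L^{0F}|I(L).
\]
The theorem is proved.

\section*{5. The variety of homomorphisms}

\sub{5.1} In this section $p$ is arbitrary. We prove a result which controls the numbers $N(G^F)$ for disconnected $G$.

A variety over $\kk$ is \emph{of Tate type} if, for some model over a finite field $\mathbf F_{q'}$, all eigenvalues of Frobenius on its $l$-adic cohomology with compact support are integral powers of $q'$. A \emph{stratification} is a finite partition which can be ordered so that all initial unions are closed. A variety is of Tate type if its strata are. The product of $Y$ with an affine space is of Tate type if and only if $Y$ is.

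\stat{Proposition 5.2}{The variety $\Hom(\pi,G)$ is of Tate type.}

The proof is given in 5.3--5.5. Let $B=TU$ be a Borel subgroup of $G^0$ and put $\mathsf N=N_G(T)$. Each $a\in G$ lies in $U\nu(a)U$ for a unique $\nu(a)\in\mathsf N$. On a $(B,B)$-double coset we can write $a=v\,\nu(a)\,v'$, where $v,v'\in U$ and $\nu(a)$ are morphisms of $a$. The length of $n\in\mathsf N$ is the number of positive roots which it makes negative.

A map $m$ from a torus $S$ to $\mathsf N$ is \emph{monomial} if it is a constant times a homomorphism $S\to T$. Products and inverses of monomial maps are monomial.

\sub{5.3} Let $m_1,\dots,m_r:S\to\mathsf N$ be monomial. We show:

(a) \emph{$Y=\{(z,u_1,\dots,u_r)\in S\times U^r;\ m_1(z)u_1\cdots m_r(z)u_r=1\}$ is of Tate type.}

\noindent
Suppose that $m_i=m'm''$, with $m',m''$ monomial and with lengths adding. Then $m'(z)um''(z)=v\,m_i(z)\,v'$, where $v,v'\in U$ are morphisms of $(z,u)\in S\times U$. We can absorb $v,v'$ in the cyclically neighbouring variables $u_j$. So replacing $m_i$ by the two terms $m',m''$ replaces $Y$ by $Y\times U$. We may therefore assume that each $m_i$ either has length $0$ or represents a simple reflection of $G^0$.

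We prove the following by induction on $j$. The variety $S\times U^{j-1}$ has a stratification such that each stratum is isomorphic over $S$ to some $S\times(\kk^*)^a\times\kk^b$, and on it $n=\nu(m_1u_1\cdots u_{j-1}m_j)$ is a monomial map of $S\times(\kk^*)^a$.

This is clear for $j=1$. On a stratum for $j$ write the product as $vnv'$, and take $u=v'u_j$ as the new variable. We must find $\nu(num)$, where $m=m_{j+1}$. If $m$ has length $0$, it is $nm$. Otherwise let $\alpha$ be the simple root of $m$, and write $u=x_\alpha(t)u'$ with $u'\in U\cap mUm^{-1}$. If $n(\alpha)>0$ then again $\nu(num)=nm$. If $n(\alpha)<0$ we make two strata, $t=0$ and $t\ne0$. On the first, $\nu(num)=nm$. On the second we use the relation
\[
x_\alpha(t)=x_{-\alpha}(t^{-1})\,\check\alpha(t)n_\alpha\,x_{-\alpha}(t^{-1}),
\]
where $n_\alpha\in\mathsf N$ is constant. It gives $\nu(num)=n\check\alpha(t)n_\alpha m$. This completes the induction.

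Now $Y$ is the subvariety of $S\times U^{r-1}$ where $\nu(m_1u_1\cdots m_r)=1$. Its intersection with a stratum is empty, or is the product of an affine space with a fibre of a homomorphism of tori. Such a fibre is isomorphic to a finite disjoint union of tori. This proves (a).

\sub{5.4} Define $\mu:G^{2g}\to G$ by $\mu(a,b)=\prod_i[a_i,b_i]$. We show:

(a) \emph{$\mu^{-1}(U)$ is of Tate type.}

\noindent
Let $R\subset G^{2g}\times U^{4g}$ be defined by
\[
\prod_{i=1}^g\bigl(a_iu_{4i-3}b_iu_{4i-2}a_i^{-1}u_{4i-1}b_i^{-1}u_{4i}\bigr)=1 .
\]
With $a'=(u_3u_2)^{-1}a$ and $b'=u_1bu_2$ we have
\[
au_1bu_2a^{-1}u_3b^{-1}u_4=u_3u_2\,[a',b']\,u_1u_4 .
\]
We make this substitution in each factor. We then move all elements of $U$ to the right, which conjugates each pair $a'_i,b'_i$ by a word in $u_1,\dots,u_{4g-1}$. Solving for $u_{4g}$ we find that $R\cong\mu^{-1}(U)\times U^{4g-1}$.

On the other hand, we can stratify $R$ by the $(B,B)$-double cosets containing the $a_i,b_i$. Each double coset is the product of a coset of $T$ in $\mathsf N$ with an affine space of unipotent factors. These factors can be absorbed in the $u_j$. So each stratum is the product of an affine space with a variety as in 5.3(a), for $S=T^{2g}$. This proves (a).

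\sub{5.5} Let $\mathcal B$ be the variety of Borel subgroups of $G^0$ and $\delta=\dim\mathcal B$. Put $\tilde R=\{(z,B')\in G^{2g}\times\mathcal B;\ \mu(z)\in U_{B'}\}$, where $U_{B'}$ is the unipotent radical of $B'$. Over each Schubert cell, $\tilde R$ is the product of the cell with $\mu^{-1}(U)$. Hence $\tilde R$ is of Tate type.

The variety $\tilde R$ is the pullback by $\mu$ of the Springer resolution of the unipotent variety of $G^0$. The direct image of $\bar{\mathbf Q}_l[2\delta]$ under this resolution is a semisimple perverse sheaf. Its isotypic component supported at $1$ is the skyscraper sheaf with stalk $H^{2\delta}(\mathcal B)=\bar{\mathbf Q}_l(-\delta)$; see [BM]. By proper base change, $H_c^i(\mu^{-1}(1))(-\delta)$ is a direct summand of $H_c^{i+2\delta}(\tilde R)$, compatibly with Frobenius. Since $\mu^{-1}(1)=\Hom(\pi,G)$, Proposition 5.2 is proved.

\section*{6. Polynomial count}

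\sub{6.1} Let $\tau$ be an automorphism of finite order of the algebraic group $G$. For all sufficiently divisible $n$, the map $F^n$ commutes with $\tau$, and $\tau F^n$ is a Frobenius map over $\mathbf F_{q^n}$. For $a\in G$ the automorphism $\Ad(a)\tau$ again has finite order, since $G(\kk)$ is a torsion group.

Let $u(G,F')$ be a number attached to $G$ and a Frobenius map $F'$. We say that $u$ is \emph{rational for $G$} if for each $\tau$ there is a rational function $\varphi$ such that $u(G,\tau F^n)=\varphi(q^n)$ for all sufficiently divisible $n$. This property does not change when $F$ is replaced by a power.

The varieties $G$ and $\Hom(\pi,G)$ are of Tate type, by the Bruhat decomposition and by 5.2. So the trace formula shows:

(a) \emph{$|G^F|$ and $N(G^F)$ are rational for every $G$.}

Let $Y$ be either $\cN_G$ or the set of Levi subgroups of $G$. It is a finite union of $G^0$-orbits, and the stabilizers $G^0_y$ are reductive. For each $\tau$-stable orbit choose a point $y$ and an element $a\in G^0$ such that $\Ad(a)\tau$ fixes $y$. Choose representatives $b\in G^0_y$ for the $\Ad(a)\tau$-twisted conjugacy classes in the group of components of $G^0_y$. Let $(y_j,\tau_j)$ be the finite list of all pairs $(y,\Ad(ba)\tau)$ so obtained. Lang's theorem gives, for sufficiently divisible $n$,
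\[
\sum_{y\in Y^{\tau F^n}}u(y,\tau F^n)=\sum_j\frac{|(G^0)^{\tau F^n}|}{|(G^0_{y_j})^{\tau_jF^n}|}\,u(y_j,\tau_jF^n),\tag{b}
\]
for any function $u$ which is invariant under simultaneous conjugation by $G^0$. The list $(y_j,\tau_j)$ does not depend on $n$.

\stat{Lemma 6.2}{If $p>3\dim G$, then $\LL(G)$, $\PP(G)$, $I(G)$, $|X_G^F|$ and $|(X_G^{irr})^F|$ are rational for $G$.}

Multiplying $\tau$ by an element of $\Ad(G^0)$ replaces $\tau F^n$ by a conjugate. So for $\LL(G)$ we may assume that $\tau$ stabilizes $T$ and $B$. For sufficiently divisible $n$, the torus $S=(T^\tau)^0$ is a maximal split torus for $F'=\tau F^n$. The closed dominant cone $Y_S^+$ is a fundamental domain for $G^{0F'}$ on the building. Thus
\[
\LL(G,F')=\int_{x\in Y_S^+}|G^{0F'}|\,|L_x^{0F'}|^{-1}\,q^{ns\dim U_x}\,N(L_x^{F'}).
\]
The pair $(L_x,U_x)$ is constant on the pieces of a finite polyhedral partition of $Y_S^+$ which does not depend on $n$. By 6.1(a), $\LL(G)$ is rational.

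By Theorem 3.2, 6.1(b) and induction on $\dim G$, we see that $\PP(G)$ is rational. Next, 4.5(a) expresses $I(G)$ through $\PP(G)$ and the $I(L)$ with $L\ne G$. Such an $L$ has smaller dimension than $G$, or has the same dimension and fewer components. When we apply 6.1(b), the signs $\varepsilon(\cZ_L^0)$ do not depend on $n$. So $I(G)$ is rational by induction. The last two assertions follow from 4.5(b),(c).

\stat{Theorem 6.3}{Let $G$ be a complex reductive group, not necessarily connected. Let $X$ be one of the varieties $X_G$, $X_G^{irr}$, or the quotient of one of them by $G/G^0$. There are a finitely generated subring $A\subset\mathbf C$, a model $\mathcal X$ of $X$ over $A$, and a polynomial $E\in\mathbf Z[t]$ such that
\[
|\mathcal X(\Fq)|=E(q)\quad\text{for every homomorphism }A\to\Fq .
\]
The $E$-polynomial of $X$ in the variables $u,v$ is $E(uv)$. For $X_G$ and $X_G^{irr}$, the values $E(q)$ are given by {\rm4.5} and {\rm3.7(a)}.}

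Choose $A$ so that $G$ has a smooth affine model $\mathcal G$ over $A$, with reductive identity component and constant group of components. By [Sh], the quotient $\Hom(\pi,\mathcal G)/\!/\mathcal G^0$ is of finite type over $A$, its geometric points are the closed orbits in the geometric fibres, and invariant closed subsets have closed images in it. The irreducible locus is the complement of the image of the set where the stabilizer has dimension greater than $\dim\cZ_G$. This gives $\mathcal X$ in all cases.

We invert in $A$ a prime $l$ and all primes $\le3\dim G$. After a further localization, the sheaves $\mathcal H^i$ of $l$-adic cohomology with compact support of $\mathcal X\to\operatorname{Spec}A$ are lisse, and have filtrations with lisse pure quotients [D, 3.3]. After a finite extension of $A$, the fundamental group of $\operatorname{Spec}A$ acts trivially modulo $l^2$ on $\mathbf Z_l(1)$ and on a lattice in each $\mathcal H^i$.

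Fix $A\to\Fq$. By Lemma 6.2 there is a rational function $E$ with $|\mathcal X(\mathbf F_{q^n})|=E(q^n)$ for all multiples $n$ of some $n_0$. (For the quotients by $G/G^0$ we average over $\tau=\Ad(a)$, where $a$ runs over representatives of the components.) Since $E$ takes integer values at infinitely many integers, it is a polynomial.

The eigenvalues of Frobenius on the stalks of the $\mathcal H^i$, and the number $q$, are congruent to $1$ modulo $l^2$. So they generate a torsion-free group, and distinct elements $\alpha$ of this group give linearly independent functions $n\mapsto\alpha^n$ on the positive multiples of $n_0$. Count the eigenvalues on $\mathcal H^i$ with the sign $(-1)^i$. The trace formula now shows that the multiplicity of $q^j$ is the coefficient of $t^j$ in $E$, and that all other eigenvalues have multiplicity $0$.

In particular $|\mathcal X(\Fq)|=E(q)$. Moreover, the coefficient of $t^j$ is the alternating sum of the ranks of the parts of weight $2j$ of the $\mathcal H^i$. So $E$ has integer coefficients and does not depend on $A\to\Fq$. The assertion on the $E$-polynomial is then Katz's theorem [HR, Appendix]. The theorem is proved.

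\section*{7. Examples}

\sub{7.1} We put $\pp(G)=\PP(G)/|G^F|$. After division by $|G^F|$, the right hand side of Theorem 3.2 becomes the sum of $q^{sd(e)}\pp(Z_{e,h})$ over the $G^F$-orbits of nilpotent elements in $\fg^F$. We find
\begin{align*}
\pp(SL_2)&=\zeta_{SL_2(q)}-q^s(q-1)^{s+1}-2^{s+2}q^s,\\
\pp(GL_2)&=-\zeta_{GL_2(q)}+q^s(q-1)^{2s+2}+q^s(q-1)^{s+1},\\
\pp(U_2)&=\zeta_{U_2(q)}-q^s(q^2-1)^{s+1}-q^s(q+1)^{s+1}.
\end{align*}
For $G=SL_2$, Theorem 4.5 gives
\[
|X_G^F|=\pp(SL_2)+\tfrac12q\bigl((q-1)^{s+1}+(q+1)^{s+1}\bigr).
\]
This is the formula of [MM].

\sub{7.2} Let $E_n$ and $E_n^{irr}$ be the counting polynomials of $X_G$ and $X_G^{irr}$ for $G=GL_n$. Put $\pp_n=\pp(GL_n)$, $t=q^{1-g}$ and $\Phi(z)=\sum_{n\ge0}t^{n^2}\zeta_{GL_n(q)}z^n$. For a partition $\lambda$ let $m_i$ be the multiplicity of the part $i$, and let $\langle\lambda\rangle$ be the sum of the squares of the parts of the transpose. Theorem 3.2 reads
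\[
\Phi(z)^{-1}=\sum_\lambda t^{\langle\lambda\rangle}z^{|\lambda|}\prod_i\pp_{m_i}.
\]
This determines the $\pp_n$. With the plethystic exponential and logarithm, Theorem 4.5 becomes
\[
\sum_{n\ge1}E_n^{irr}z^n=(1-q)\Log\sum_{n\ge0}\pp_nz^n,\qquad
\sum_{n\ge0}E_nz^n=\Exp\sum_{n\ge1}E_n^{irr}z^n .
\]
Green's formula for the character degrees gives, as in [HR],
\[
\Phi(z)=\Exp\Bigl((q-1)\Log\sum_\lambda t^{\langle\lambda\rangle}z^{|\lambda|}\prod_k(q^k-1)^s\Bigr),
\]
where $k$ runs over the hook lengths of $\lambda$.

\sub{7.3} The symplectic groups cannot be separated from the full orthogonal groups. Let $\pp_m^+$ (resp. $\pp_m^-$) be the sum of $\pp(G)$ over the isomorphism classes of nondegenerate quadratic (resp. symplectic) spaces of dimension $m$ over $\Fq$, where $G$ is the isometry group. Let $\Phi^\pm(z)$ be the sum of $t^{\dim G}\zeta_{G^F}z^m$ over the same spaces and over all $m\ge0$. Let $o(\lambda)$ be the number of odd parts of $\lambda$. Theorem 3.2 reads
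\[
\frac{\Phi^\pm(z)}{\Phi(z^2)}=\sum_\lambda t^{(\langle\lambda\rangle\mp o(\lambda))/2}z^{|\lambda|}\prod_{i\text{ odd}}\pp^\pm_{m_i}\prod_{i\text{ even}}\pp^\mp_{m_i}.
\]

\sub{7.4} Let $G$ be of type $G_2$. The nonzero nilpotent orbits have dimensions $6,8,10,12$, and the groups $Z_{e,h}$ are $SL_2$, $SL_2$, $S_3$, $\{1\}$. Hence
\begin{align*}
\pp(G)={}&\zeta_{G_2(q)}-2q^{5s}\zeta_{GL_2(q)}+q^{6s}(q-1)^{2s+2}\\
&-(q^{3s}+q^{4s})\,\pp(SL_2)-q^{5s}(2\cdot6^s+4\cdot3^s+2\cdot2^s)-q^{6s}.
\end{align*}
Theorem 4.5 gives
\begin{align*}
|X_G^F|={}&\pp(G)-q\,\pp(GL_2)+q\,\pp(U_2)+\tfrac12q^2(q^2-1)^{s+1}\\
&+\tfrac1{12}(q^2+4q)(q-1)^{2s+2}+\tfrac1{12}(q^2-4q)(q+1)^{2s+2}\\
&+\tfrac16(q^2+q)(q^2+q+1)^{s+1}+\tfrac16(q^2-q)(q^2-q+1)^{s+1}.
\end{align*}
As a check, take $g=1$. The group $G_2(q)$ has $q^2+2q+9$ conjugacy classes, and the formula gives $q^4+q^2+1$. This is the number of rational points of $(T\times T)/W$.

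\end{document}
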